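# Nonlinear F-equivalence for parabolic systems and exact feedback linearization of the Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether a feedback and a change of unknown can turn a nonlinear parabolic equation exactly into a linear one with a prescribed decay rate. We prove that this is possible, locally and in every space dimension, for semilinear equations that are analytic in the unknown and its gradient, provided the control region satisfies the geometric control condition. The change of unknown and the feedback are analytic, and nothing is assumed about resonances, spectral gaps or multiplicities. In particular, near any smooth steady flow on a torus, the controlled Navier–Stokes equations are conjugate to the damped Stokes system. We also treat boundary control, including the two- and three-dimensional Navier–Stokes equations near rest with a tangential control. Conversely, the Navier–Stokes equations on a torus cannot be linearized with finitely many controls, or from a region whose closure misses a closed geodesic, and the result does not extend to quasilinear diffusion. The conjugacy is constructed in imaginary time.

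## 1. Introduction

We are interested in control systems of the form
$$\partial_tu=\mathcal Au+F(u)+Bk(t),\tag{1.1}$$
where $\mathcal A$ is a second-order elliptic operator, $F$ vanishes to second order at $u=0$, and $B$ describes how the control $k$ acts. One way to stabilize (1.1) is to show that its closed loop is a simple system written in other coordinates. For $F=0$, this is the F-equivalence problem.

**PROBLEM 1.** *Given a stable operator $D$, find an isomorphism $T$ and a linear feedback $K$ such that $T(\mathcal A+BK)=DT$.*

In finite dimension the problem goes back to Brunovský [6]; see also [9]. For PDE it is the basis of Volterra backstepping [24, 27] and of Fredholm backstepping [10, 16, 17]. These methods use one-dimensional structure, symmetry of the domain [26], or gaps in the spectrum. Boulard and Hayat [5] removed such restrictions for parabolic operators by choosing a target that differs from $\mathcal A$ on finitely many modes. They deduced the local stabilization of nonlinear equations, including the Navier–Stokes and quasilinear heat equations.

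In [5, 10], as in other approaches to local stabilization [3, 4], the nonlinearity is handled as a perturbation. It is still present after the change of unknown. The nonlinear version of Problem 1 asks us to remove it.

**PROBLEM 2.** *Given a stable linear operator $D$, find a local diffeomorphism $T$ and a feedback $K$ such that $u$ solves (1.1) with $k=K(u)$ if and only if $w=T(u)$ solves $\partial_tw=Dw$.*

For ODE, feedback linearization is a classical subject [18]. The closed-loop form above was solved by Kazantzis and Kravaris [19], who place the poles away from resonances and apply an analytic theorem of Poincaré–Lyapunov type. For PDE, the closest work is that of Vazquez and Krstic [25] on one-dimensional parabolic equations with Volterra nonlinearities, and that of Krstic [20] on one-dimensional transport equations. Koopman methods linearize finitely many coordinates [7, 28]. Without control, Lu [21] proved a topological linearization theorem for one-dimensional scalar reaction–diffusion equations, and Foias and Saut [13] constructed a normal form of the Navier–Stokes equations with values in a Fréchet space. We know of no general solution of Problem 2 in space dimension two or more.

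The difficulty appears when one expands $T^{-1}$ in eigenmodes of $D$. Each coefficient solves an equation for $\mathcal A-\mu$, where $\mu$ is a sum of eigenvalues of $D$. Such sums meet or approach the spectrum of $\mathcal A$, and a nonlinearity such as $u\cdot\nabla u$ costs one derivative at each order. Nor can one use the usual limit formulas for a conjugacy, because they run a heat flow backward.

Our main result solves Problem 2. Precise statements are Theorems 3.1 and 3.2.

**THEOREM 1.1.** *Let $F$ be analytic in $u$ and $\nabla u$, and let $\lambda\in\mathbb R$.*

- *On a closed manifold of any dimension, with a control region satisfying the geometric control condition, Problem 2 has an analytic solution with $D=\Delta-\lambda$. This includes the Navier–Stokes equations on a torus near any smooth steady flow.*
- *In a smooth bounded domain of dimension at most four, with control on the boundary, Problem 2 has an analytic solution with $D=A-\lambda$. Here $A$ is a Dirichlet operator $\Delta+c(x)$ or the Stokes operator, and $F$ is affine in $\nabla u$ if the dimension is three or four.*

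The second result shows that these hypotheses cannot be weakened much (Theorem 3.4).

**THEOREM 1.2.** *On a torus, Problem 2 has no $C^2$ solution, for any normal target $D$, in each of the following cases:*

- *the Navier–Stokes equations near rest, with finitely many scalar controls;*
- *the same equations, with a control region whose closure misses a closed geodesic;*
- *a quasilinear heat equation with $a'(0)\ne0$, where $a(u)$ is the diffusivity, and a control region that is not dense.*

Thus linearization has a geometric threshold that local stabilization does not have. In particular, the F-equivalence of [5], which uses finitely many controls, cannot be upgraded to a $C^2$ conjugacy of the nonlinear Navier–Stokes flow on a torus.

The proof of Theorem 1.1 starts from a classical property of holomorphic vector fields: a holomorphic map that conjugates two of them also conjugates their multiples by $i$. We may therefore replace the heat equation by a complexified Schrödinger equation. The target then has bounded solutions for all times, positive and negative. Geometric control provides a right inverse of the Schrödinger operator, modulo the control, that commutes with time translations and gains one derivative. A single fixed point argument then treats all orders and all resonances at once.

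The gain of a derivative through localized damping is due to Aloui [1], and our gauge transformation follows Doi [11]. We use function spaces introduced by Chemin and Lerner [8]. Using a conservative equation to control a parabolic one is in the spirit of transmutation [22].

Section 2 fixes the setting, Section 3 states the results, and Section 4 gives examples. Theorem 1.1 is proved in Section 5 and Theorem 1.2 in Section 6.

## 2. Settings and notations

### 2.1. Functional setting

Let $M$ be a closed connected Riemannian manifold of dimension $d$. The unknown takes values in $\mathbb R^n$. The symbol $\mathbb P$ denotes one of two projectors:

- the identity;
- in the *incompressible case*, where $M$ is a flat torus and $n=d\ge2$, the Leray projector onto divergence-free fields, constants included.

All spaces are complexified. An operator is *real* if it commutes with complex conjugation. The results of Section 3 concern real-valued functions.

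Set $\Lambda=(1-\Delta)^{1/2}$ and $H^\sigma=H^\sigma(M;\mathbb C^n)$, with norm $\|u\|_\sigma=\|\Lambda^\sigma u\|_{L^2}$. Set $\mathcal H^\sigma=\mathbb PH^\sigma$ and $\mathcal H^\infty=\bigcap_\sigma\mathcal H^\sigma$. We write $\langle u,v\rangle=\int u\cdot v$ for the bilinear pairing. An operator belongs to $\mathrm{Op}^m$ if it is bounded from Sobolev order $\sigma+m$ to order $\sigma$ for every $\sigma\in\mathbb R$.

We consider
$$\mathcal A=\mathbb P(\Delta+b\cdot\nabla+c),\qquad F(u)=\mathbb Pf(x,u,\nabla u).$$
Here $b$ is a smooth real vector field acting on each component, and $c$ is a smooth real matrix. The notation $\nabla u$ stands for the derivatives of $u$ along a fixed finite family of real vector fields spanning $TM$.

**Assumption 1.** The function $f(x,y,p)$ is smooth, and it is holomorphic in $(y,p)$ on a fixed complex neighborhood of the origin. It is real for real arguments and vanishes to second order at $(y,p)=0$. The exponent $s$ satisfies $s>2$ and one of the following:

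- $s>d/2+1$;
- $s>d/2$, and $f$ is affine in $p$.

Throughout, $r=s-2>0$.

### 2.2. Control setting

**Internal control.** An open set $\omega\subset M$ satisfies the *geometric control condition* (GCC) if every geodesic ray meets it [23]. By compactness, there are then a nonnegative $\chi\in C_c^\infty(\omega)$ and $t_*,c_*>0$ such that every unit-speed geodesic $x(t)$ satisfies
$$\int_0^{t_*}\chi(x(t))\,dt\ge c_*.\tag{2.1}$$
We fix such a $\chi$ and set $Bk=\mathbb P(\chi k)$.

**Boundary control.** Let $\Omega\subset\mathbb R^d$ be a smooth bounded domain, and let the coefficients be defined near $\overline\Omega$. Let $\mathbb P_\Omega$ be the identity or, in the incompressible case, the Leray projector of $\Omega$. It is bounded on $H^\sigma(\Omega)$ for $\sigma\ge0$. Set
$$E^\sigma=\mathbb P_\Omega H^\sigma(\Omega),\qquad \mathcal A_\Omega=\mathbb P_\Omega(\Delta+c),\qquad F_\Omega(u)=\mathbb P_\Omega f(x,u,\nabla u).$$
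In the incompressible case, $E^\sigma$ consists of divergence-free fields tangent to $\partial\Omega$. No other boundary condition is imposed in $E^\sigma$.

**Assumption 2.** In the boundary case, $s<5/2$, $b=0$, and $c(x)$ is symmetric. In the incompressible boundary case, $c=0$.

Let $A$ be the Dirichlet realization of $\mathcal A_\Omega$. It is self-adjoint and bounded above, with compact resolvent. Let $W^\sigma=\mathrm{Dom}((C-A)^{\sigma/2})$, with $C$ large, normed by $\|(C-A)^{\sigma/2}w\|_{L^2}$. Elliptic regularity gives $W^\sigma\subset E^\sigma$ for $\sigma\ge0$. By [14, 15] and elliptic regularity, since $0<r<1/2$,
$$W^r=E^r,\qquad W^s=\{w\in E^s:\ w|_{\partial\Omega}=0\},\tag{2.2}$$
with equivalent norms.

In the internal case we put $E^\sigma=W^\sigma=\mathcal H^\sigma$. In both cases, a *solution* on a time interval $I$ belongs to $C(I;E^s)\cap C^1(I;E^r)$.

### 2.3. Frequency decomposition

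Let $P_j=\mathbf 1_{[2^j,2^{j+1})}(\Lambda)$ for $j\ge0$. Let $X^\sigma$ be the Banach space of functions $u:\mathbb R\to H^\sigma$ such that each $P_ju$ is continuous and
$$\|u\|_{X^\sigma}^2=\sum_{j\ge0}4^{j\sigma}\sup_{\tau\in\mathbb R}\|P_ju(\tau)\|_{L^2}^2<\infty .$$
It embeds in $C_b(\mathbb R;H^\sigma)$. Set $\mathcal X^\sigma=\mathbb PX^\sigma$. Time translations are isometries of these spaces, and so is
$$(Ju)(\tau)=\overline{u(-\tau)}.$$
The next two lemmas are proved in Appendix B.

**LEMMA 2.1.** *Let $\varepsilon>0$.*

1. *If $R(\tau)$ is strongly continuous and uniformly bounded from $H^{\sigma\pm\varepsilon}$ to $H^{\sigma'\pm\varepsilon}$, then it acts boundedly from $X^\sigma$ to $X^{\sigma'}$.*
2. *Let $D=\Delta-\lambda$ in the internal case and $D=A-\lambda$ in the boundary case. If $R$ is bounded from $W^{\sigma\pm\varepsilon}$ to $H^{\sigma'\pm\varepsilon}$, then $w\mapsto Re^{i\tau D}w$ is bounded from $W^\sigma$ to $X^{\sigma'}$.*

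**LEMMA 2.2.** *Under Assumption 1, $F$ is holomorphic from a ball of $X^s$ centered at $0$ to $\mathcal X^{s-1}$. It commutes with translations and with $J$, and $F(0)=0$, $F'(0)=0$. Moreover, $F'(U)$ extends to a bounded operator from $X^r$ to $\mathcal X^{r-1}$ that depends continuously on $U\in X^s$.*

## 3. Main results

### 3.1. F-equivalence results

**THEOREM 3.1 (Internal control).** *Suppose that Assumption 1 holds and that $\omega$ satisfies GCC. Let $\lambda\in\mathbb R$. There exist a neighborhood $\mathcal O$ of $0$ in $\mathcal H^s$, an analytic diffeomorphism $T$ from $\mathcal O$ onto a ball of $\mathcal H^s$, and an analytic map $K:\mathcal O\to H^{s-1}$, with $T(0)=0$ and $K(0)=0$, having the following property. A curve $u$ in $\mathcal O$ solves*
$$\partial_tu=\mathcal Au+F(u)+BK(u)\tag{3.1}$$
*if and only if $w=T(u)$ solves $\partial_tw=\Delta w-\lambda w$.*

The feedback loses at most one derivative, so (3.1) is again a semilinear parabolic equation with principal part $\Delta$.

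**THEOREM 3.2 (Boundary control).** *Suppose that Assumptions 1 and 2 hold. Let $\lambda\in\mathbb R$. There exists an analytic diffeomorphism $T$ from a neighborhood $\mathcal O$ of $0$ in $E^s$ onto a ball of $E^s$, with $T(0)=0$ and $I-T'(0)$ compact, having the following property. Set*
$$K(u)=(u-T(u))|_{\partial\Omega}.$$
*A curve $u$ in $\mathcal O$ solves*
$$\partial_tu=\mathcal A_\Omega u+F_\Omega(u),\qquad u|_{\partial\Omega}=K(u),\tag{3.2}$$
*if and only if $w=T(u)$ solves*
$$\partial_tw=\mathcal A_\Omega w-\lambda w,\qquad w|_{\partial\Omega}=0 .$$

The feedback has the usual backstepping form. Its linear part is compact from $E^s$ to $H^{s-1/2}(\partial\Omega)$. The assumptions allow any analytic $f$ for $d\le2$, and any $f$ affine in the gradient for $d\le4$.

### 3.2. Rapid stabilization results

**COROLLARY 3.3.** *Let $\nu>0$. Take $\lambda=\nu$ and $D=\Delta-\lambda$ in Theorem 3.1, or $\lambda=\nu+\max\operatorname{spec}A$ and $D=A-\lambda$ in Theorem 3.2. Let $u_0\in E^s$ be small, and assume $u_0|_{\partial\Omega}=K(u_0)$ in the boundary case. Then the closed loop has exactly one solution in $\mathcal O$ starting from $u_0$, namely*
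$$u(t)=T^{-1}\big(e^{tD}T(u_0)\big),\qquad t\ge0,$$
*and $\|u(t)\|_{E^s}\le Ce^{-\nu t}\|u_0\|_{E^s}$.*

*Proof.* We have $\|e^{tD}\|_{\mathcal L(W^s)}\le e^{-\nu t}$, and both $T$ and $T^{-1}$ are Lipschitz near $0$. Apply the theorems. ∎

Local stabilization itself can be obtained by perturbation [3, 5]. The new information is the exact formula for the flow.

### 3.3. Obstructions

Call a control system on $M$ *$C^2$-linearizable* if there exist:

- a real Hilbert space $W$ and a normal operator $D$ generating a strongly continuous semigroup on $W$;
- a $C^2$ map $\Phi$ from a neighborhood of $0$ in $W$ to $\mathcal H^s$, with $\Phi(0)=0$ and $\Phi'(0)$ an isomorphism,

such that, for every small $w\in\mathrm{Dom}(D)$, the curve $\Phi(e^{tD}w)$ solves the system for small $t\ge0$, in the sense of distributions and for some control.

This definition imposes nothing on the feedback. It covers the conclusion of Theorem 3.1, and it allows all the targets considered in [5].

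**THEOREM 3.4.** *Let $M=\mathbb R^d/(2\pi\mathbb Z)^d$ and $s>\max(2,d/2)$. None of the following systems is $C^2$-linearizable.*

1. *$\partial_tu=\mathbb P\big(\Delta u-u\cdot\nabla u+\sum_{j=1}^mk_j(t)B_j\big)$, where $d\ge2$ and $B_1,\dots,B_m$ are arbitrary real distributions.*
2. *$\partial_tu=\mathbb P(\Delta u-u\cdot\nabla u+k)$, where $d\geq2$, the control $k$ is supported in $\overline\omega$, and some closed geodesic does not meet $\overline\omega$.*
3. *$\partial_tu=\operatorname{div}(a(u)\nabla u)+k$, where $u$ is scalar, $a$ is smooth, $a(0)=1$, $a'(0)\ne0$, and $k$ is supported in a fixed closed set different from $M$.*

**REMARK 3.5.** Theorems 3.1 and 3.2 are local, and we do not estimate the size of $\mathcal O$. As in Problem 2, they concern the closed loop: we do not impose the normalization $TB=B$ of [5, 9], and the target has no new input. We do not treat nonanalytic nonlinearities or control on only part of the boundary.

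## 4. Applications and examples

### 4.1. Semilinear heat equations on manifolds

Let $u_*$ be a smooth equilibrium of the scalar equation
$$\partial_tu=\Delta u+g(x,u,\nabla u),$$
with $g$ smooth in $x$ and analytic in its other arguments, uniformly near $(u_*,\nabla u_*)$. The equation for $u-u_*$ has the form (1.1). Theorem 3.1 therefore applies in every dimension, however unstable $u_*$ is. Examples are the Allen–Cahn, Fisher and viscous Hamilton–Jacobi equations.

If $(e_j)$ is an eigenbasis of $\Delta$, the functions $u\mapsto\langle T(u-u_*),e_j\rangle$ form a full system of analytic coordinates. Each of them evolves as a pure exponential along the closed loop.

### 4.2. Navier–Stokes equations on a torus

On a flat torus, GCC holds exactly when every closed geodesic meets $\omega$. Indeed, the closure of a ray that avoids $\omega$ is a translate of a subtorus. It still avoids $\omega$, and it contains a closed geodesic.

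**COROLLARY 4.1.** *Let $u_*$ be a smooth steady solution of the Navier–Stokes equations on $\mathbb T^d$, $d\ge2$, with force $g$. Let $s>\max(2,d/2)$ and $\lambda\in\mathbb R$. If every closed geodesic meets $\omega$, there are analytic maps $T$ and $K$ such that, near $u_*$, the change of unknown $w=T(u-u_*)$ conjugates*
$$\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=g+\chi K(u-u_*),\qquad \operatorname{div}u=0,$$
*to*
$$\partial_tw-\Delta w+\lambda w=0,\qquad\operatorname{div}w=0 .$$
*If some closed geodesic avoids $\overline\omega$, no such maps exist for $u_*=0$, $g=0$.*

*Proof.* Apply Theorem 3.1 with $b=-u_*$, $cv=-v\cdot\nabla u_*$ and $f=-v\cdot\nabla v$. The last assertion is Theorem 3.4(2). ∎

### 4.3. Navier–Stokes equations in a bounded domain

Let $d\in\{2,3\}$ and $s\in(2,5/2)$. Theorem 3.2 applies with $f=-u\cdot\nabla u$. The feedback $K(u)$ is tangent to the boundary, because it is the trace of an element of $E^s$.

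Hence, in any smooth bounded domain, a tangential boundary velocity makes the Navier–Stokes flow near rest analytically conjugate to the no-slip Stokes flow with arbitrary damping.

### 4.4. Quasilinear heat equation

Quasilinear heat equations are locally stabilized in [5] with one scalar control. Theorem 3.4(3) shows that, on a torus, they cannot be linearized even by controlling everywhere outside a small ball. The restriction in Theorem 3.1 to nonlinearities of differential order at most one is therefore necessary.

## 5. Main proofs

### 5.1. Proof strategy

We construct $\Phi=T^{-1}$ in four steps.

1. We build a right inverse $G$ of the Schrödinger operator associated with $\mathcal A$, modulo the control.
2. We construct the linear part $S=\Phi'(0)$, first for internal and then for boundary control.
3. We correct each curve $Se^{i\tau D}w$ into a solution of the nonlinear equation in imaginary time. Its value at $\tau=0$ defines $\Phi(w)$.
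4. We differentiate at $\tau=0$ and divide by $i$, which returns us to real time.

### 5.2. A right inverse in imaginary time

In this subsection $\omega\subset M$ satisfies GCC.

**LEMMA 5.1.** *For $\vartheta\in\{0,1\}$, there exist $Z,Q\in\mathrm{Op}^0$ and $K_1\in\mathrm{Op}^1$ such that*
$$(\mathcal A+BK_1)e^Z=e^Z(\Delta+i\vartheta\Lambda+Q)\quad\text{on }\mathcal H^\infty .$$
*For $\vartheta=0$ these operators can be chosen real.*

*Proof.* Let $\gamma_t$ be the geodesic flow on $S^*M$ and $\Xi$ its generator. We first solve a transport equation modulo $\chi$.

Put $I(t,\zeta)=\int_0^t\chi(\gamma_{t'}\zeta)\,dt'$. Choose a smooth $\beta$ with $\beta(0)=1$ and $\beta=0$ on $[c_*,\infty)$. For $g\in C^\infty(S^*M)$, set
$$z(\zeta)=-\int_0^{t_*}\beta(I(t,\zeta))\,g(\gamma_t\zeta)\,dt .$$
Since $\Xi I=\partial_tI-\chi$, condition (2.1) gives
$$\Xi z=g+\chi\int_0^{t_*}\beta'(I)\,g\circ\gamma_t\,dt .$$
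Take $g(x,\xi)=(\vartheta-b\cdot\xi)/2$. Then $2\Xi z+b\cdot\xi-\vartheta\in\chi C^\infty(S^*M)$.

Let $Z_0$ be a scalar classical pseudodifferential operator of order zero with principal symbol $z$. The principal symbol of $[\Delta,Z_0]$ is $2i|\xi|\,\Xi z$. There is therefore a scalar pseudodifferential operator $K_1$ of order one such that
$$[\Delta,Z_0]+b\cdot\nabla-i\vartheta\Lambda+\chi K_1\in\mathrm{Op}^0 .\tag{5.1}$$
If $\vartheta=0$, we may replace $Z_0$ and $K_1$ by their averages with their complex conjugates, and (5.1) still holds.

Set $Z=\mathbb PZ_0\mathbb P$ and $Z'=[\Delta,Z]$. The projector $\mathbb P$ is pseudodifferential of order zero and commutes with $\Delta$. The principal symbols of $Z$ and $Z'$ are scalar multiples of that of $\mathbb P$. Hence $[Z',Z]$ and $[\Lambda,Z]$ belong to $\mathrm{Op}^0$. Now use
$$[Y,e^{tZ}]=\int_0^te^{t'Z}[Y,Z]e^{(t-t')Z}\,dt' .$$
With $Y=Z'$ and $Y=\Lambda$, it shows that these operators commute with $e^{tZ}$ modulo $\mathrm{Op}^0$, uniformly for $t\in[0,1]$. With $Y=\Delta$, it then gives $[\Delta,e^Z]\equiv Z'e^Z$ modulo $\mathrm{Op}^0$. By (5.1),
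$$(\mathcal A+BK_1)e^Z\equiv e^Z\Delta+(Z'+\mathbb P\,b\cdot\nabla+BK_1)e^Z\equiv e^Z(\Delta+i\vartheta\Lambda)$$
modulo $\mathrm{Op}^0$. ∎

**LEMMA 5.2.** *If $\psi\in\mathcal H^\infty$ satisfies $\mathcal A^*\psi=\mu\psi$ with $\mu\in\mathbb C$, and $B^*\psi=\chi\psi=0$, then $\psi=0$.*

*Proof.* We use Aronszajn's theorem [2]: a smooth vector-valued function on a connected manifold that satisfies $|\Delta\psi|\le C(|\psi|+|\nabla\psi|)$ and vanishes on an open set is zero. This settles the case $\mathbb P=I$.

In the incompressible case,
$$\Delta\psi-b\cdot\nabla\psi+\tilde c\psi+\nabla q=\mu\psi$$
for a smooth matrix $\tilde c$ and a smooth pressure $q$. Taking the divergence and using $\operatorname{div}\psi=0$ gives $|\Delta q|\le C(|\psi|+|\nabla\psi|)$. On a ball where $\psi=0$, the pressure is constant, and we normalize it to be zero. Apply the same theorem to $(\psi,q)$. ∎

**LEMMA 5.3.** *There exists $K_0\in\mathrm{Op}^1$ such that $i(\mathcal A+BK_0)$ generates a semigroup $V(t)$ on every $\mathcal H^\sigma$, with*
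$$\|V(t)\|_{\mathcal H^\sigma\to\mathcal H^{\sigma+\theta}}\le C_\sigma t^{-\theta},\qquad t>0,\quad\theta\in\{0,2\}.\tag{5.2}$$

*Proof.* Apply Lemma 5.1 with $\vartheta=1$, and put $\mathcal A_1=\mathcal A+BK_1$. Then $i\mathcal A_1$ is conjugate by $e^Z$ to $i\Delta-\Lambda+iQ$.

The semigroup $e^{t(i\Delta-\Lambda)}$ maps $\mathcal H^\sigma$ to $\mathcal H^{\sigma+\theta}$ with norm at most $Ct^{-\theta}$. For $\theta\in\{0,1/2\}$ and $0<t\le1$, Duhamel's formula preserves this bound under any perturbation in $\mathrm{Op}^0$. The semigroup property extends it to all $\theta\in\frac12\mathbb N$. Thus the semigroup of $i\mathcal A_1$, and that of any $\mathrm{Op}^0$ perturbation of it, satisfies these short-time bounds and is compact for $t>0$.

For such a semigroup, each right half-plane contains finitely many eigenvalues of the generator, and the growth bound equals the spectral bound [12]. Let $\Pi$ be the spectral projector of $i\mathcal A_1$ for the eigenvalues with real part at least $-1$. It has finite rank, and the ranges of $\Pi$ and $\Pi^*$ consist of smooth functions.

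An eigenvector of $\mathcal A_1^*$ annihilated by $B^*$ is an eigenvector of $\mathcal A^*$, so Lemma 5.2 excludes it. By the Hautus test, the finite-dimensional pair $(i\mathcal A_1\Pi,\,i\Pi B)$ is controllable with smooth controls. Choose a linear map $k_0:\operatorname{Ran}\Pi\to C^\infty$ that places its poles in $\{\operatorname{Re}<-1\}$, and set $K_0=K_1+k_0\Pi$.

The operator $i(\mathcal A+BK_0)$ is block triangular with respect to $\Pi$, and its spectrum lies in $\{\operatorname{Re}<-1\}$. Also $Bk_0\Pi\in\mathrm{Op}^0$. Hence $V$ satisfies the short-time bounds and decays exponentially on $\mathcal H^0$. For $t\ge2$, the identity $V(t)=V(1)V(t-2)V(1)$ gives exponential decay between any two Sobolev spaces. This proves (5.2). ∎

**PROPOSITION 5.4.** *There exist complex-linear operators $G$ and $\Gamma$, bounded for every $\sigma\in\mathbb R$ as maps*
$$G:\mathcal X^{\sigma-1}\to\mathcal X^\sigma,\qquad\Gamma:\mathcal X^{\sigma-1}\to X^{\sigma-1},$$
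*that commute with translations and with $J$. For $g\in\mathcal X^{\sigma-1}$, we have $Gg\in C^1(\mathbb R;\mathcal H^{\sigma-2})$ and*
$$\partial_\tau Gg=i\big(\mathcal AGg+B\Gamma g+g\big).\tag{5.3}$$

*Proof.* For $g$ with finitely many nonzero dyadic components, set
$$G_+g(\tau)=i\int_0^\infty V(t)g(\tau-t)\,dt,\qquad\Gamma_+=K_0G_+ .$$
The integral converges by (5.2), and (5.3) holds for $(G_+,\Gamma_+)$.

Using (5.2) with $\sigma=\pm m$, we obtain for every $m>0$
$$\|P_jV(t)P_l\|_{L^2\to L^2}\le C_m2^{-m|j-l|}\min\big(1,(2^jt)^{-2}\big).$$
Integration in $t$ gives
$$\sup_\tau\|P_jG_+g\|_{L^2}\le C_m2^{-j}\sum_l2^{-m|j-l|}\sup_\tau\|P_lg\|_{L^2}.$$
Take $m>|\sigma-1|$. Young's inequality shows that $G_+$ extends boundedly from $\mathcal X^{\sigma-1}$ to $\mathcal X^\sigma$. Lemma 2.1 gives the bound for $\Gamma_+$, and (5.3) passes to the limit.

Since $\mathcal A$ and $B$ are real, $(JG_+J,\,J\Gamma_+J)$ also satisfies (5.3). Define
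$$G=\tfrac12(G_++JG_+J),\qquad\Gamma=\tfrac12(\Gamma_++J\Gamma_+J).$$
These operators have all the stated properties. ∎

We record two consequences.

First, for $\mu\in\mathbb R$ and $g\in\mathcal H^\infty$, put $R_\mu g=G(e^{i\mu\,\cdot}g)(0)$. The operators $R_\mu$ are real and bounded on each $\mathcal H^\sigma$, uniformly in $\mu$. Translation invariance gives $G(e^{i\mu\,\cdot}g)(\tau)=e^{i\mu\tau}R_\mu g$. Hence, by (5.3),
$$(\mu-\mathcal A)R_\mu g-g\in B(C^\infty).\tag{5.4}$$

Second, let $D$ be as in Lemma 2.1, and let $Y$ be a real operator bounded from $W^{\sigma\pm\varepsilon}$ to $\mathcal H^{\sigma\pm\varepsilon}$. Put
$$Y^\sharp w=G(Ye^{i\,\cdot D}w)(0),\qquad Y^\flat w=\Gamma(Ye^{i\,\cdot D}w)(0).$$
These are real bounded operators from $W^\sigma$ to $\mathcal H^{\sigma+1}$ and $H^\sigma$, respectively. Translation invariance gives $G(Ye^{i\,\cdot D}w)(\tau)=Y^\sharp e^{i\tau D}w$. Differentiating at $\tau=0$, we get
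$$Y^\sharp D=\mathcal AY^\sharp+BY^\flat+Y\quad\text{on }W^{\sigma+2}.\tag{5.5}$$

### 5.3. The linear part: internal control

**PROPOSITION 5.5.** *Let $D=\Delta-\lambda$. There exist a real operator $S$, which is an isomorphism of every $\mathcal H^\sigma$, and a real $L\in\mathrm{Op}^1$ such that*
$$SD=\mathcal AS+BL.\tag{5.6}$$

*Proof.* Apply Lemma 5.1 with $\vartheta=0$. It gives $(\mathcal A+BK_1)e^Z=e^ZD+Y$, with $Y\in\mathrm{Op}^0$ real. By (5.5), $S=e^Z+Y^\sharp$ satisfies (5.6) with $L=K_1e^Z+Y^\flat$.

Let $\mathcal S$ be the set of real operators $S\in e^Z+\mathrm{Op}^{-1}$ that satisfy (5.6) for some real $L\in\mathrm{Op}^1$. We have just shown that it is nonempty. Each element is Fredholm of index zero on every $\mathcal H^\sigma$. Its kernel and the kernel of its adjoint consist of smooth functions.

Choose $S\in\mathcal S$ with kernel of minimal dimension, and suppose that this dimension is positive. We work in the real spaces. For $\mu\in\mathbb R$, set
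$$\mathcal N_\mu=\{\varphi\in\mathcal H^\infty:\ (\mathcal A-\mu)\varphi\in B(C^\infty)\}.$$
This space is infinite-dimensional, since it contains every element of $\mathcal H^\infty$ with compact support in $\{\chi>0\}$. If $De=\mu e$ and $\varphi\in\mathcal N_\mu$, then
$$S+\langle\cdot,e\rangle\varphi\in\mathcal S.\tag{5.7}$$

*Step 1: there is $\mu_0$, depending only on $\operatorname{Ran}S$, such that $\mathcal N_\mu\not\subset\operatorname{Ran}S$ for $\mu<\mu_0$.*

We begin with an invariance argument that is standard in Fredholm backstepping [10]. The adjoint of (5.6) is $DS^*=S^*\mathcal A^*+L^*B^*$. If $B^*$ vanished on $\ker S^*$, this nonzero finite-dimensional space would be invariant under $\mathcal A^*$. Its complexification would contain an eigenvector, contradicting Lemma 5.2.

So there are $z\in\ker S^*$ and a smooth $k$ with $\langle Bk,z\rangle\neq0$. By (5.4),
$$\varphi_\mu=Bk+\mu^{-1}\mathcal ABk+\mu^{-1}R_\mu\mathcal A^2Bk$$
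belongs to $\mathcal N_\mu$. It tends to $Bk$ as $\mu\to-\infty$. Hence $\langle\varphi_\mu,z\rangle\ne0$ for $\mu$ sufficiently negative, and then $\varphi_\mu\notin\operatorname{Ran}S$.

*Step 2: if $De=\mu e$ and $e$ is not orthogonal to $\ker S$, then $\mathcal N_\mu\subset\operatorname{Ran}S$.*

Otherwise, choose $\varphi\in\mathcal N_\mu\setminus\operatorname{Ran}S$. The operator (5.7) then has kernel $\ker S\cap e^\perp$, which contradicts minimality.

Let $\mathcal L_0$ be the finite-dimensional span of the eigenvectors of $D$ with eigenvalue at least $\mu_0$. Steps 1 and 2 show that $\ker S\subset\mathcal L_0$.

*Step 3: contradiction.*

Choose $w\in\ker S$ and an eigenvector $e$ of $D$, with eigenvalue $\mu$, such that $\langle w,e\rangle=1$. By Step 2, the infinite-dimensional space $\mathcal N_\mu$ lies in $\operatorname{Ran}S$. There is therefore a smooth $y\notin\mathcal L_0$ with $Sy\in\mathcal N_\mu$. Subtracting a multiple of $w$, we may assume $\langle y,e\rangle=0$.

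The operator $I+\langle\cdot,e\rangle y$ is then invertible. By (5.7),
$$\widetilde S=S\big(I+\langle\cdot,e\rangle y\big)$$
belongs to $\mathcal S$. It is also minimal and has the same range as $S$. Steps 1 and 2 thus give $\ker\widetilde S\subset\mathcal L_0$. But $\widetilde S(w-y)=Sw=0$, and $w-y\notin\mathcal L_0$. This is a contradiction.

So $S$ is injective, and hence invertible on every $\mathcal H^\sigma$. ∎

### 5.4. The linear part: boundary control

Place $\overline\Omega$ inside a cube $(-R,R)^d$, viewed in the torus $M=\mathbb R^d/(4R\mathbb Z)^d$. Extend $c$ and $f$ to $M$ by a cutoff in $x$. The set $\omega=M\setminus\overline\Omega$ satisfies GCC, because every ray leaves the cube. Section 5.2 therefore applies on $M$.

Let $\rho u=\mathbb P_\Omega(u|_\Omega)$. Let $\mathcal E$ be a real extension operator, bounded from $H^\sigma(\Omega)$ to $H^\sigma(M)$ for all $\sigma\ge0$. Put $\iota=\mathbb P\mathcal E$. We claim that
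$$\rho\iota=I,\qquad\rho B=0,\qquad\rho F(\mathcal Eu)=F_\Omega(u),\qquad\rho\mathcal A=\mathcal A_\Omega\rho .\tag{5.8}$$
These identities are immediate when $\mathbb P=I$. In the incompressible case, $\rho$ annihilates gradients, so $\rho\mathbb P=\rho$. This gives the first three. For the last one, let $v$ be divergence-free. Then $v|_\Omega-\rho v$ is the gradient of a harmonic function, and its Laplacian vanishes.

**PROPOSITION 5.6.** *Let $D=A-\lambda$. There exists a real isomorphism $S:W^r\to E^r$ with the following properties:*

- *$S-I$ is compact from $W^s$ to $E^s$;*
- *$SD=\mathcal A_\Omega S$ on $W^s$;*
- *$w\mapsto\mathcal ESe^{i\tau D}w$ is bounded from $W^\sigma$ to $X^\sigma$ for $\sigma\in\{r,s\}$.*

*Proof.* Set $X_0=\lambda\rho\,\iota^\sharp$. It maps $W^\sigma$ to $E^{\sigma+1}$ for every $\sigma>0$. By (5.5) and (5.8), $X_0D=\mathcal A_\Omega X_0+\lambda$. Therefore
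$$(I+X_0)D=\mathcal A_\Omega(I+X_0)\quad\text{on }W^s.\tag{5.9}$$
It remains to modify $I+X_0$ on finitely many modes so that it becomes invertible.

Let $P_L$ be the spectral projector of $A$ for $[-N,\infty)$, and let $P_H=I-P_L$. The operator $X_0$ is compact on $W^r=E^r$. Hence $S_1=I+X_0P_H$ is invertible on $W^r$ for large $N$. Fix such an $N$ and define
$$\varpi=P_LS_1^{-1},\qquad\mathcal U=\{\psi\in E^s:\ \varpi\psi=0\},\qquad B_L\psi=\varpi\mathcal A_\Omega\psi .$$
The map $\varpi$ is the identity on $\operatorname{Ran}P_L$, and its kernel is $S_1P_HW^r$. Write $A_L=A|_{\operatorname{Ran}P_L}$.

We claim that $(A_L,B_L)$, with input space $\mathcal U$, is controllable. Let $a\in\operatorname{Ran}P_L$ and $\mu\in\mathbb R$. By (5.4) and (5.8), $\varphi=-\rho R_\mu\iota a$ solves $(\mathcal A_\Omega-\mu)\varphi=a$. Write $\varphi=a'+\psi$, with $a'=\varpi\varphi$ and $\psi\in\mathcal U$. Then
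$$a=(A_L-\mu)a'+B_L\psi .$$
The spectrum of $A_L$ is real, so the Hautus test proves the claim.

By Theorem A.1, there are an automorphism $T_L$ of $\operatorname{Ran}P_L$ and a linear map $k_L:\operatorname{Ran}P_L\to\mathcal U$, both real, such that
$$A_LT_L+B_Lk_L=T_L(A_L-\lambda).$$
Let $(e_j)$ be a real orthonormal eigenbasis of $\operatorname{Ran}P_L$, with $De_j=\mu_je_j$. Put $\varphi_j^0=T_Le_j+k_Le_j$. Then $\varpi(\mathcal A_\Omega-\mu_j)\varphi_j^0=0$, so
$$(\mathcal A_\Omega-\mu_j)\varphi_j^0=S_1h_j\quad\text{for some }h_j\in P_HW^r.$$
The number $\mu_j$ is not in the spectrum of $D$ restricted to $\operatorname{Ran}P_H$. We can therefore set
$$\varphi_j=\varphi_j^0-S_1(D-\mu_j)^{-1}h_j\in E^s .$$
By (5.9), $\mathcal A_\Omega\varphi_j=\mu_j\varphi_j$. Also $\varpi\varphi_j=T_Le_j$. Define
$$S=(I+X_0)P_H+\sum_j\langle\cdot,e_j\rangle\varphi_j .$$
Then $SD=\mathcal A_\Omega S$. The operator $S_1^{-1}S$ is block triangular with diagonal blocks $T_L$ and $I$, so $S$ is invertible on $W^r$. The difference $S-I$ is the sum of $X_0P_H$ and an operator of finite rank, so it is compact from $W^s$ to $E^s$.

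The last property follows from Lemma 2.1(2) for $(I+X_0)P_H$. For the finite sum, it follows from $\mathcal E\varphi_j\in H^s$. ∎

### 5.5. The nonlinear conjugacy

We now treat both cases together.

- In the internal case, put $\rho=\mathcal E=I$ and $(\mathcal A_E,F_E,B_E)=(\mathcal A,F,B)$.
- In the boundary case, put $(\mathcal A_E,F_E,B_E)=(\mathcal A_\Omega,F_\Omega,0)$ and $L=0$.

In both cases,
$$SD=\mathcal A_ES+B_EL,\qquad\rho\mathcal A=\mathcal A_E\rho,\qquad\rho B=B_E,\qquad\rho F(\mathcal Eu)=F_E(u).\tag{5.10}$$
For $\sigma\in\{r,s\}$, the map $\mathcal Yw=\mathcal ESe^{i\,\cdot D}w$ is bounded from $W^\sigma$ to $X^\sigma$. By Lemma 2.1(1), $\mathcal E\rho$ is bounded on $X^\sigma$.

**PROPOSITION 5.7.** *On a ball $\mathcal B$ centered at $0$ in the complex space $W^s$, there exist holomorphic maps $\Phi:\mathcal B\to E^s$ and $\kappa:\mathcal B\to H^{s-1}$ with the following properties.*

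1. *Both are real on real arguments and vanish at $0$, and $\Phi'(0)=S$.*
2. *$\Phi'(w)$ extends to a complex-linear isomorphism from $W^r$ to $E^r$, which depends continuously on $w\in\mathcal B$.*
3. *A continuous curve $w$ in $\mathcal B$ is $C^1$ in $W^r$ if and only if $\Phi(w)$ is $C^1$ in $E^r$. In that case $\partial_t\Phi(w)=\Phi'(w)\partial_tw$.*
4. *For every $w\in\mathcal B$,*
$$\Phi'(w)Dw=\mathcal A_E\Phi(w)+F_E(\Phi(w))+B_E\kappa(w)\quad\text{in }E^r.\tag{5.11}$$

*Proof.* Consider the equation
$$v=GF(\mathcal Yw+\mathcal E\rho v),\qquad v\in\mathcal X^s.\tag{5.12}$$
The map $F$ loses one derivative and $G$ regains it. By Lemma 2.2 and Proposition 5.4, the right-hand side is holomorphic near the origin of $W^s\times\mathcal X^s$, and it vanishes to second order there.

By the holomorphic implicit function theorem, for $w$ in a small ball $\mathcal B$, equation (5.12) has a unique solution $v[w]$ in a fixed small ball of $\mathcal X^s$. This solution is holomorphic in $w$ and vanishes to second order at $w=0$.

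The group $e^{i\tau D}$ and complex conjugation preserve $\mathcal B$. Translations and $J$ preserve the ball of $\mathcal X^s$ and commute with $G$, $F$ and $\mathcal E\rho$. Uniqueness therefore gives
$$v[e^{i\tau D}w]=v[w](\cdot+\tau),\qquad v[\bar w]=Jv[w].\tag{5.13}$$
Set $U[w]=\mathcal Yw+\mathcal E\rho v[w]$ and define
$$\Phi(w)=Sw+\rho\,v[w](0),\qquad\kappa(w)=Lw+\big(\Gamma F(U[w])\big)(0).$$
Property 1 follows, with reality coming from (5.13).

For property 2, let $h\in W^s$. The derivative $z$ of $v$ at $w$ in the direction $h$ solves
$$z=GF'(U[w])\,(\mathcal Yh+\mathcal E\rho z).$$
By Lemma 2.2, the operator $GF'(U[w])$ is bounded from $X^r$ to $\mathcal X^r$. It depends continuously on $w$ and vanishes at $w=0$. After shrinking $\mathcal B$, we can solve this equation in $\mathcal X^r$ by a Neumann series, for every $h\in W^r$. This extends $\Phi'(w)$, continuously in $w$. Since $\Phi'(0)=S$ is invertible, so is $\Phi'(w)$ on a smaller ball.

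For property 3, write
$$\Phi(w(t+\delta))-\Phi(w(t))=M_\delta\,\big(w(t+\delta)-w(t)\big),$$
where $M_\delta$ is the average of $\Phi'$ on the segment joining the two points. By property 2, $M_\delta$ tends to the isomorphism $\Phi'(w(t))$ in $\mathcal L(W^r,E^r)$ as $\delta\to0$. So one difference quotient converges exactly when the other does. Continuity of the derivatives also follows from property 2.

Finally, (5.13) gives
$$\Phi(e^{i\tau D}w)=Se^{i\tau D}w+\rho\,v[w](\tau).$$
Differentiate at $\tau=0$ in $E^r$. Use property 3 on the left. On the right, use (5.3) and (5.10), together with $U[w](0)=\mathcal E\Phi(w)$. The result is
$$\Phi'(w)(iDw)=i\big(\mathcal A_E\Phi(w)+F_E(\Phi(w))+B_E\kappa(w)\big).$$
Because $\Phi'(w)$ is complex-linear, we can divide by $i$. This proves (5.11). ∎

### 5.6. Last step

We restrict to real functions. Let $w$ be a continuous curve in $\mathcal B$, and let $u=\Phi(w)$. By Proposition 5.7, $u$ is $C^1$ in $E^r$ exactly when $w$ is $C^1$ in $W^r$. In that case,
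$$\partial_tu-\mathcal A_Eu-F_E(u)-B_E\kappa(w)=\Phi'(w)(\partial_tw-Dw).\tag{5.14}$$
Since $\Phi'(w)$ is injective on $W^r$, the left-hand side vanishes if and only if $\partial_tw=Dw$.

*Proof of Theorem 3.1.* The operator $S$ is an isomorphism of $\mathcal H^s$, so $\Phi$ is an analytic diffeomorphism on a small ball. Set $T=\Phi^{-1}$ and $K=\kappa\circ T$. Then (5.14) is the required equivalence. ∎

*Proof of Theorem 3.2.* We first extend $\Phi$ from $W^s$ to $E^s$. Let $\Pi$ be the orthogonal projector of $E^s$ onto $W^s$. The operator $\widehat S=I+(S-I)\Pi$ is a compact perturbation of the identity, and it is injective on $W^s$.

Its kernel is thus a finite-dimensional space meeting $W^s$ only at $0$. Choose a bounded projector onto this kernel that vanishes on $W^s$. Compose it with an isomorphism from the kernel onto a complement of $\operatorname{Ran}\widehat S$. This gives a finite-rank operator $\mathcal R$ that vanishes on $W^s$ and makes $\widehat S+\mathcal R$ invertible. Define
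$$\Theta(w)=\Phi(\Pi w)+(I-\Pi)w+\mathcal Rw .$$
Then $\Theta=\Phi$ on $W^s$, and $\Theta'(0)=\widehat S+\mathcal R$. Hence $\Theta$ is an analytic diffeomorphism on a small ball of $E^s$. Its inverse $T$ has $I-T'(0)$ compact.

Let $w=T(u)$. The condition $u|_{\partial\Omega}=K(u)$ says exactly that $w|_{\partial\Omega}=0$. By (2.2), this means $w\in W^s$, and then $u=\Phi(w)$. Identity (5.14), with $B_E=0$, completes the proof. ∎

## 6. Obstructions to linearization

We prove Theorem 3.4 by testing the quadratic part of the conjugacy equation against oscillating functions that the control does not see.

Let $F_2$ be the symmetric bilinear form giving the quadratic part of the nonlinearity.

- In cases 1 and 2, $F_2(\varphi,z)=-\frac12\mathbb P(\varphi\cdot\nabla z+z\cdot\nabla\varphi)$. We set $p=1$.
- In case 3, $F_2(\varphi,z)=\frac12a'(0)\Delta(\varphi z)$. We set $p=2$.

In all cases,
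$$\|F_2(\varphi,z)\|_{s-p}\le C\|\varphi\|_s\|z\|_s .\tag{6.1}$$

**LEMMA 6.1.** *There exist a real constant function $\varphi_0$, a number $c_0\neq0$, real numbers $\mu_N$, and functions $\psi_N\in\mathcal H^\infty$ annihilating every control term, such that for large integers $N$,*
$$\|\psi_N\|_{-s}=1,\qquad\|\psi_N\|_{p-s}\le CN^p,\qquad\|(\Delta+\mu_N)\psi_N\|_{-s}\le CN^{p-1},\tag{6.2}$$
*and, for all $z\in\mathcal H^s$,*
$$\big|2\langle F_2(\varphi_0,z),\psi_N\rangle-c_0N^p\langle z,\psi_N\rangle\big|\le CN^{p-1}\|z\|_s .\tag{6.3}$$

*Proof.* We use the following elementary fact. If the amplitudes $\theta_N$ are bounded in $C^\infty$ and bounded below in $L^2$, and $\xi\in\mathbb Z^d\setminus\{0\}$, then $\|\theta_Ne^{iN\xi\cdot x}\|_\sigma$ is comparable to $N^\sigma$ for every $\sigma$.

In cases 1 and 2, take $\xi\in\mathbb Z^d\setminus\{0\}$, a unit vector $\eta\perp\xi$, and a nonzero smooth function $\theta$ with $\xi\cdot\nabla\theta=0$. Let $\psi_N$ be the normalization in $H^{-s}$ of
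$$\big(\xi(\eta\cdot\nabla)-\eta(\xi\cdot\nabla)\big)\big(\theta e^{iN\xi\cdot x}\big)=\big((\eta\cdot\nabla\theta)\xi-iN|\xi|^2\theta\eta\big)e^{iN\xi\cdot x}.$$
This field is divergence-free. We choose $\xi$ and $\theta$ as follows.

- In case 2, $\xi$ is the direction of the closed geodesic, and $\theta$ is supported in a tube around it that avoids $\overline\omega$.
- In case 1, $\xi=(1,0,\dots,0)$. We take $\theta=\theta_N$ of unit $L^2$ norm in the span of $1,e^{ix_2},\dots,e^{imx_2}$, satisfying the $m$ linear conditions $\langle B_j,\psi_N\rangle=0$.

The amplitude is constant along $\xi$. Hence, with $\mu_N=N^2|\xi|^2$, the operator $\Delta+\mu_N$ acts on $\psi_N$ by taking the Laplacian of the amplitude. This gives (6.2). For $\varphi_0=\xi$,
$$2\langle F_2(\xi,z),\psi_N\rangle=\langle z,\xi\cdot\nabla\psi_N\rangle=iN|\xi|^2\langle z,\psi_N\rangle ,$$
which gives (6.3).

In case 3, normalize $\theta e^{iNx_1}$, where $\theta\ne0$ is smooth and supported outside the control set. Take $\mu_N=N^2$ and $\varphi_0=1$. Then (6.2) holds. Since $2\langle F_2(1,z),\psi_N\rangle=a'(0)\langle z,\Delta\psi_N\rangle$, estimate (6.3) holds with $c_0=-a'(0)$. ∎

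*Proof of Theorem 3.4.* Suppose that $(W,D,\Phi)$ exists. Put $S=\Phi'(0)$ and $\Phi_2=\Phi''(0)$, extended to the complexification of $W$. Let $F$ denote the full nonlinear term.

Test the equation for $\Phi(e^{tD}w)$ against $\psi_N$. The control term disappears. At $t=0$ we obtain, for small $w\in\mathrm{Dom}(D)$,
$$\langle\Phi'(w)Dw,\psi_N\rangle=\langle\Phi(w),\Delta\psi_N\rangle+\langle F(\Phi(w)),\psi_N\rangle .$$
Replace $w$ by $\varepsilon w$, identify the terms of order one and two in $\varepsilon$, and polarize. For all $h,y\in\mathrm{Dom}(D)$, this gives
$$\langle SDy,\psi_N\rangle=\langle Sy,\Delta\psi_N\rangle\tag{6.4}$$
and
$$\begin{aligned}2\langle F_2(Sh,Sy),\psi_N\rangle={}&\langle\Phi_2(h,(D+\mu_N)y),\psi_N\rangle+\langle\Phi_2(Dh,y),\psi_N\rangle\\&-\langle\Phi_2(h,y),(\Delta+\mu_N)\psi_N\rangle .\end{aligned}\tag{6.5}$$
The two terms containing $\mu_N$ in (6.5) cancel each other.

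Define $y_N\in W$ by $(y,y_N)_W=\langle Sy,\psi_N\rangle$ for all $y\in W$. Since $S$ is an isomorphism, $\|y_N\|_W$ is bounded above and below. Also $\langle Sy_N,\psi_N\rangle=\|y_N\|_W^2$.

By (6.2) and (6.4), $y_N\in\mathrm{Dom}(D^*)$ and $\|(D^*+\mu_N)y_N\|_W\le CN^{p-1}$. Since $D$ is normal, $y_N\in\mathrm{Dom}(D)$ and the same bound holds for $(D+\mu_N)y_N$. Thus (6.5) gives, for each fixed $h$,
$$|\langle F_2(Sh,Sy_N),\psi_N\rangle|\le C_hN^{p-1}.\tag{6.6}$$

By density, for any $\varepsilon>0$ we can choose $h\in\mathrm{Dom}(D)$ with $\|Sh-\varphi_0\|_s\le\varepsilon$. Then (6.1)–(6.3) give
$$2|\langle F_2(Sh,Sy_N),\psi_N\rangle|\ge\big(|c_0|\,\|y_N\|_W^2-C\varepsilon\big)N^p-CN^{p-1},$$
with $C$ independent of $\varepsilon$. Fix $\varepsilon$ small and let $N\to\infty$. This contradicts (6.6). ∎

## Appendix A. Finite-dimensional F-equivalence

**THEOREM A.1.** *Let $(A,B)$ be a controllable pair of real matrices, with any number of inputs, and let $\lambda\in\mathbb R$. There exist real matrices $T$ and $k$, with $T$ invertible, such that $AT+Bk=T(A-\lambda)$.*

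*Proof.* The spaces $\sum_{l\le j}A^l\operatorname{Ran}B$ are unchanged when $A$ is replaced by $A-\lambda$. Hence $(A,B)$ and $(A-\lambda,B)$ have the same controllability indices. By Brunovský's theorem [6], two controllable pairs with the same indices are feedback equivalent. In particular, $T^{-1}(A+BK)T=A-\lambda$ for some $T$ and $K$. Take $k=KT$. ∎

In Section 5.4, we apply this after restricting $B_L$ to a finite-dimensional input space on which it has the same range.

## Appendix B. Dyadic estimates

*Proof of Lemma 2.1.* The two hypotheses in part 1 give
$$2^{j\sigma'}\|P_jR(\tau)P_l\|_{L^2\to L^2}\le C\,2^{-\varepsilon|j-l|}\,2^{l\sigma}.$$
Take suprema in $\tau$, sum over $l$, and apply Young's inequality.

For part 2, use on the right the dyadic spectral projectors of $(C-D)^{1/2}$, with $C$ large. The group $e^{i\tau D}$ preserves the norm of each dyadic component. ∎

*Proof of Lemma 2.2.* We first show that $X^\alpha$ is an algebra for $\alpha>d/2$. Decompose
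$$uv=\sum_lP_lu\,P_{\le l}v+\sum_lP_{<l}u\,P_lv .$$
For $q_l=P_lu\,P_{\le l}v$, the Sobolev embedding and the usual tame product estimate give
$$\|q_l\|_0+2^{-l(\alpha+1)}\|q_l\|_{\alpha+1}\le C\|P_lu\|_0\|v\|_\alpha .$$
Hence
$$2^{j\alpha}\|P_jq_l\|_0\le C\min\big(2^{(j-l)\alpha},2^{l-j}\big)\,2^{l\alpha}\|P_lu\|_0\|v\|_\alpha .$$
Take suprema in $\tau$ and apply Young's inequality. The second sum is treated in the same way.

Next, recall the Sobolev product rule $H^\alpha\cdot H^\beta\subset H^\gamma$, valid if
$$\alpha+\beta>0,\qquad\gamma\le\beta,\qquad\gamma<\alpha,\qquad\gamma<\alpha+\beta-d/2 .$$
These conditions survive a small simultaneous change of $\beta$ and $\gamma$. Lemma 2.1(1) therefore gives, under the same conditions,
$$X^\alpha\cdot X^\beta\subset X^\gamma.\tag{B.1}$$

Expand $f$ in powers of $(y,p)$. By Cauchy's estimates, the $H^s$ norms of its coefficients grow at most geometrically with the degree.

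Suppose first that $s>d/2+1$. The series for $f$, $\partial_yf$ and $\partial_pf$, evaluated at $(U,\nabla U)$, converge in the algebra $X^{s-1}$ for $U$ small in $X^s$. The extension of $F'(U)$ follows from (B.1) with $(\alpha,\beta,\gamma)=(s-1,s-3,s-3)$.

Suppose now that $f=f_0(x,y)+f_1(x,y)p$ and $s>d/2$. The series for $f_0$, $f_1$ and their $y$-derivatives converge in $X^s$. Holomorphy of $F$ follows from (B.1) with $(s,s-1,s-1)$. Finally,
$$F'(U)z=\mathbb P\big(f_1\nabla z+(\partial_yf_0+\partial_yf_1\nabla U)z\big).$$
Use (B.1) with $(s,s-3,s-3)$ for the first term and with $(s-1,s-2,s-3)$ for the second.

In both cases, the symmetry properties and the vanishing at the origin follow directly from Assumption 1. ∎
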